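# The velocity gradient alone controls blow-up in ideal magnetohydrodynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a Sobolev solution of the incompressible MHD equations with no viscosity and no resistivity, on $\mathbb R^3$ or $\mathbb R^2$, stays regular as long as $\int\|\nabla u\|_{L^\infty}dt$ is finite. No bound on the magnetic field or the current is assumed. The best previous velocity-only criterion required a full extra derivative. We deduce a velocity-only regularity estimate for the dissipative equations that is uniform as the dissipation vanishes.

## 1. Introduction

The incompressible MHD equations for $z=(u,b)$ are
$$
\begin{aligned}
&\partial_tu+u\cdot\nabla u+\nabla\Pi=b\cdot\nabla b+\nu\Delta u,\\
&\partial_tb+u\cdot\nabla b=b\cdot\nabla u+\eta\Delta b,\qquad \operatorname{div}u=\operatorname{div}b=0 .
\end{aligned}\tag{1}
$$
The system is *ideal* if $\nu=\eta=0$. We write $\omega=\operatorname{curl}u$ and $j=\operatorname{curl}b$.

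A basic question is whether the velocity alone governs regularity, or whether the magnetic field can become singular while the flow stays tame.

### Known results

With dissipation, the velocity suffices.

- For $\nu,\eta>0$, He–Xin [9] and Zhou [16] proved Serrin-type criteria on $u$ alone. Chen, Miao and Zhang extended them to $L^q_tB^s_{p,\infty}$ [5] and to the Beale–Kato–Majda endpoint [4].
- For $\nu=0<\eta$, the condition $\omega\in L^1_t\mathrm{BMO}$ suffices (Lei–Zhou [12]).
- For $\eta=0<\nu$, the condition $\nabla u\in L^1_tL^\infty_x$ suffices (Fan–Ozawa [7]).

All these proofs use parabolic smoothing.

For the ideal system, the analogue of the Beale–Kato–Majda theorem [1] is due to Caflisch, Klapper and Steele [2]. It requires both fields:
$$\int_0^T(\|\omega\|_\infty+\|j\|_\infty)\,dt<\infty .$$
So does its refinement by Cannone, Chen and Miao [3]. To my knowledge, the best criterion involving only the velocity is that of Cobb and Fanelli [6]:
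$$\int_0^T\|\nabla^2u\|_\infty\,dt<\infty .\tag{2}$$
They ascribe the extra derivative to the hyperbolic nature of the system, since the equation for $\nabla b$ contains $b\cdot\nabla\nabla u$. We show that the whole derivative can be removed.

### New results

**Theorem 1.** *Let $d\in\{2,3\}$, $\sigma>d/2+1$ and $T<\infty$. Let $z\in C([0,T);H^\sigma(\mathbb R^d))$ solve (1) with $\nu=\eta=0$. If*
$$\kappa:=\int_0^T\|\nabla u(t)\|_\infty\,dt<\infty,\tag{3}$$
*then $\sup_{t<T}\|z(t)\|_{H^\sigma}$ is bounded by a constant depending only on $\sigma$ and on upper bounds for $\|z(0)\|_{H^\sigma}$, $T$ and $\kappa$. In particular, the solution continues beyond $T$.*

Condition (2) implies (3), by interpolation with the energy. Unlike (2), condition (3) is invariant under both scalings of the ideal equations. It is the classical Lipschitz criterion for the Euler equations. Together with the results above, Theorem 1 shows that (3) prevents blow-up for every $\nu,\eta\ge0$.

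**Corollary 2.** *Let $d,\sigma$ be as above. Given $A,T,\kappa>0$, there are $\nu_0,R>0$ with the following property. Suppose $\nu,\eta\ge0$, $\nu+\eta\le\nu_0$, and $z\in C([0,T];H^\sigma)$ solves (1) with $\|z(0)\|_{H^\sigma}\le A$ and $\int_0^T\|\nabla u\|_\infty dt\le\kappa$. Then $\sup_{t\le T}\|z(t)\|_{H^\sigma}\le R$.*

Thus, for fixed smooth data, the peak current cannot diverge as the dissipation vanishes unless $\int_0^T\|\nabla u\|_\infty dt$ diverges. We do not decide whether $\nabla u$ can be replaced by $\omega$ in (3).

### Idea of the proof

Because $b$ is frozen into the fluid, (3) makes the flow along magnetic field lines uniformly bi-Lipschitz for a short parameter range, however large $\nabla b$ becomes. A large $\nabla b$ must therefore oscillate along field lines. The momentum equation says that variation of the current along field lines produces vorticity, which (3) controls.

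We turn these two facts into a BMO bound for time averages of the current. In three dimensions the stretching term $j\cdot\nabla b$ obstructs this. We handle it by treating the components of $j$ parallel and perpendicular to $b$ separately. A bisection in time then removes the averaging at the cost of a factor $\log\log\|z\|_{H^\sigma}$, which is small enough to close the estimate.

The string equation in Section 3 is classical; see Newcomb [14], and [8] for a recent use of Lagrangian coordinates in ideal MHD. Lemma 8 uses Campanato's comparison with harmonic functions.

## 2. Conventions and standard facts

Let $Q=Q(x,r)$ denote a ball, $\lambda Q$ its concentric dilate, and $f_Q$ the mean of $f$ on $Q$. Put
$$\langle f\rangle_{p,Q}=\Big(|Q|^{-1}\int_Q|f|^p\Big)^{1/p}.$$
For two points $a,\tilde a$ write $\tilde f=f(\tilde a)$ and $\delta f=f(a)-f(\tilde a)$. For a function $F(a,\tilde a)$, let $\|F\|_Q$ be its root mean square over $Q\times Q$. Then $\|\delta f\|_Q$ is comparable to $\langle f-f_Q\rangle_{2,Q}$, and
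$$\|f\|_*=\sup_Q\|\delta f\|_Q$$
is the BMO seminorm. Composition with a volume-preserving 2-Lipschitz diffeomorphism increases it by at most an absolute factor.

We use three standard facts.

**(F1) Local theory** [10, 13, 15]. Divergence-free $H^\sigma$ data give a unique ideal solution, which continues as long as its $H^\sigma$ norm is bounded. Data in $H^\infty=\bigcap_mH^m$ give $H^\infty$ solutions. For all $\nu,\eta\ge0$,
$$\tfrac{d}{dt}\|z\|_{H^\sigma}\le C_\sigma\|\nabla z\|_\infty\|z\|_{H^\sigma}.$$

**(F2) The Kozono–Taniuchi inequality** [11]:
$$\|f\|_\infty\le C_\sigma\big(1+\|f\|_*\log(e+\|f\|_{H^{\sigma-1}})\big).$$

**(F3) Calderón–Zygmund estimates.** For $w\in W^{1,8}$,
$$\|\nabla w\|_8\le C(\|\operatorname{div}w\|_8+\|\operatorname{curl}w\|_8).$$
If $w\in H^\infty$ is divergence free, then
$$\|\nabla w\|_*\le C\|\operatorname{curl}w\|_*,\qquad
\langle\nabla w-(\nabla w)_Q\rangle_{8,Q}\le C\sum_{k\ge1}2^{-k}\langle\operatorname{curl}w\rangle_{8,2^kQ}.$$

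Theorem 1 will follow from an a priori estimate.

**Proposition 3.** *There is an absolute constant $\varepsilon\in(0,1)$ with the following property. Let $z$ be an ideal $H^\infty$ solution on $[0,\tau]$, with $\tau\le1$, such that*
$$\|z(0)\|_{H^\sigma}\le A,\qquad \int_0^\tau\|\nabla u\|_\infty dt\le\varepsilon .$$
*Then $\sup_{t\le\tau}\|z(t)\|_{H^\sigma}$ is bounded in terms of $A$ and $\sigma$.*

In Sections 3–6 we fix such a solution and take $d=3$.

The distinction between constants matters. The letter $C$ denotes an absolute constant, independent of $A$, $\sigma$ and the small number $\varepsilon$. The constant $C_A$ may depend on all three. We set
$$g(t)=1+\|\nabla u(t)\|_\infty,\qquad \mu(K)=\int_Kg\,dt,\qquad D=\partial_t+u\cdot\nabla,\qquad S=b\cdot\nabla .$$
Note that $|K|\le\mu(K)\le2$ for every interval $K\subset[0,\tau]$. Our matrix convention is $(\nabla u)_{ik}=\partial_ku_i$.

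## 3. Two commuting flows

Let $\Phi_t$ be the flow of $u$, and let $\Psi_s$ be the flow of the time-independent field $b_0=b(0)$. Define
$$X(t,s,a)=\Phi_t(\Psi_s(a)),\qquad Y=\nabla_aX,\qquad |s|\le s_0:=\frac{\varepsilon}{1+\|\nabla b_0\|_\infty}.$$
By incompressibility and Gronwall's inequality,
$$\det Y=1,\qquad |Y^{\pm1}-\mathrm{Id}|\le C\varepsilon .\tag{4}$$
We take $\varepsilon$ so small that $X(t,s,\cdot)$ and its inverse are 2-Lipschitz.

The induction equation gives $b(t,\Phi_t)=\nabla\Phi_t\,b_0$. Also $b_0(\Psi_s)=\nabla\Psi_s\,b_0$. Hence, with $U=\nabla u(t,X)$ and $B=\nabla b(t,X)$,
$$X_t=u(t,X),\qquad X_s=b(t,X)=Yb_0(a),\qquad Y_t=UY,\qquad Y_s=BY .\tag{5}$$
In particular $|Y_t|\le Cg$. The momentum equation becomes the string equation
$$X_{tt}-X_{ss}=-\nabla\Pi(t,X).$$
Therefore $Y^T(Y_{tt}-Y_{ss})=-Y^T\nabla^2\Pi\,Y$ is symmetric.

Pull back the vorticity and the current:
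$$W=Y^{-1}\omega(t,X),\qquad J=Y^{-1}j(t,X).$$
Since $\det Y=1$, for every vector $\xi$ we have
$$W\times\xi=(Y^TY_t-Y_t^TY)\xi,\qquad J\times\xi=(Y^TY_s-Y_s^TY)\xi .\tag{6}$$
Differentiate these identities. The symmetry just noted gives $W_t=J_s$. The matrix corresponding to $J_t-W_s$ is $2(Y_t^TY_s-Y_s^TY_t)$. Thus
$$W_t=J_s,\qquad |J_t-W_s|\le Cg\|\nabla b\|_\infty,\qquad |W|\le Cg .\tag{7}$$

For a vector field $f(a)$, let $f^\perp(a)$ be its component orthogonal to $b_0(a)$. Where $b_0(a)=0$, set $f^\perp(a)=0$. Put $f^\parallel=f-f^\perp$. The quantity we will control is
$$n(t)=\|\nabla b(t)\|_*+\sup_a|J^\perp(t,0,a)| .$$
The matrix $\nabla\Psi_s(a)^{-1}$ maps $J(t,0,\Psi_sa)$ to $J(t,s,a)$, and $b_0(\Psi_sa)$ to $b_0(a)$. Consequently
$$\|B(t,s,\cdot)\|_*+\sup_a|J^\perp(t,s,a)|\le Cn(t)\qquad(|s|\le s_0).\tag{8}$$

## 4. Estimates at the length scale $|b|$

An Alfvén wave travels a distance of about $|b|$ in unit time. At that scale we have uniform bounds, including near zeros of $b$.

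**Lemma 4.** *If $\rho>0$, $|b(t,x)|\le2\rho$ and $Q=Q(x,\rho)$, then at time $t$*
$$\langle\nabla b\rangle_{8,Q}+\langle\nabla u-(\nabla u)_Q\rangle_{8,Q}\le C_A .$$

*Proof.* Taking the curl of (1), the fields $\omega^\pm=\omega\pm j$ satisfy
$$(D\mp S)\omega^\pm=-j\cdot\nabla b+R^\pm,\qquad |R^\pm|\le C|\nabla u|\,(|\omega|+|\nabla b|).\tag{9}$$
The purely magnetic term is the same in both equations. Since $\xi\mapsto|\xi|^6\xi$ is odd,
$$\big||\omega^+|^6\omega^++|\omega^-|^6\omega^-\big|\le C|\omega|\,(|\omega|+|j|)^6 .$$
So $\mathcal E=|\omega^+|^8+|\omega^-|^8$ satisfies
$$D\mathcal E\le S\big(|\omega^+|^8-|\omega^-|^8\big)+Cg\,(\mathcal E+|\nabla b|^8).\tag{10}$$

Write $x=\Phi_t(a_0)$, so that $|b_0(a_0)|\le4\rho$. Define a weight for all $t'\in[0,\tau]$ by
$$\phi(t',\Phi_{t'}(a))=(1+|a-a_0|/\rho)^{-4}.$$
Then $D\phi=0$ and $\int\phi=C\rho^3$. Since $|b_0(a)|\le C_A(\rho+|a-a_0|)$, (4) and (5) give
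$$|b||\nabla\phi|\le C_A\phi .$$
Applying (F3) to $\phi^{1/8}b$, we obtain
$$\int\phi|\nabla b|^8\le C\int\phi\,\mathcal E+C_A\rho^3 .\tag{11}$$

Multiply (10) by $\phi$, integrate by parts, and use (11):
$$\frac d{dt'}\int\phi\,\mathcal E\le C_A\,g\Big(\int\phi\,\mathcal E+\rho^3\Big).$$
Initially $\int\phi\,\mathcal E\le C_A\rho^3$. By Gronwall's inequality, a bound of this form holds on $[0,\tau]$.

Since $\phi(t,\cdot)\ge3^{-4}$ on $Q$, we get $\langle\omega\rangle_{8,Q}+\langle\nabla b\rangle_{8,Q}\le C_A$. The same bound applies to each ball $2^kQ$, so (F3) gives the estimate for $\nabla u$. ∎

Apply the lemma with $\rho=r+|b(t,x)|$ and use Morrey's inequality. For all $x$ and all $r>0$,
$$\langle\nabla b\rangle_{8,Q(x,r)}+r^{-1}\operatorname*{osc}_{Q(x,r)}b\le C_A\big(1+|b(t,x)|/r\big)^{3/8}.\tag{12}$$

The next lemma says that the magnetic tension is a material derivative, up to a controlled error. Fix a nonnegative radial $\chi\in C_c^\infty(Q(0,1))$ with integral 1, and let $\chi_\rho=\rho^{-3}\chi(\cdot/\rho)$.

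**Lemma 5.** *Let $\rho>0$ and $v=u-\chi_\rho*u$. Then $|\nabla v|\le2g$. At every point where $|b(t,x)|\le2\rho$,*
$$|v|\le C_A\rho,\qquad |Sb-Dv|\le C_A\rho\,g .$$

*Proof.* The gradient bound is clear. Let $Q=Q(x,\rho)$ and $c=(\nabla u)_Q$, so $|c|\le g$. Convolution with $\chi_\rho$ preserves affine functions. Hence Lemma 4 and Morrey's inequality give $|v(x)|\le C_A\rho$.

From $Du=Sb-\nabla\Pi$ we compute
$$Dv-Sb=-\chi_\rho*(Sb)+\int\chi_\rho(x-y)\nabla u(y)\big(u(y)-u(x)\big)dy-\big(\nabla\Pi-\chi_\rho*\nabla\Pi\big).$$

The first term is bounded by $C_A\rho$, because $|b|\le C_A\rho$ on $Q$ and $\langle\nabla b\rangle_{8,Q}\le C_A$.

The second term equals
$$\int\chi_\rho(x-y)\big(\nabla u(y)-c\big)\big(u(y)-u(x)\big)dy-c\,v(x),$$
which is bounded by $C_A\rho g$.

For the third term, let $G$ be the fundamental solution of $\Delta$ and put $k=\nabla G-\chi_\rho*\nabla G$. Then $\nabla\Pi-\chi_\rho*\nabla\Pi=k*\Delta\Pi$. By Newton's theorem, $k$ is supported in $|y|\le\rho$. It is odd and satisfies $|k|\le C|y|^{-2}$. So $\int k=0$ and $\|k\|_{4/3}\le C\rho^{1/4}$.

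Now $\Delta\Pi=\operatorname{tr}[(\nabla b)^2]-\operatorname{tr}[(\nabla u)^2]$, and Lemma 4 gives
$$\|\Delta\Pi+\operatorname{tr}(c^2)\|_{L^4(Q)}\le C_A\rho^{3/4}g .$$
Hölder's inequality bounds the third term by $C_A\rho g$. ∎

In Lemma 6 and Section 5, $j$ stands for $j(t,X)=YJ$, and balls lie in the space of labels $a$. Multiplication by a merely bounded matrix does not preserve BMO. The next lemma shows that, for $Y$ and $J$, only $J^\perp$ causes a loss.

**Lemma 6.** *For all $t\in[0,\tau]$, $|s|\le s_0$ and all balls $Q$,*
$$\big\|\delta j-Y\delta J-(\delta Y)\tilde J^\perp\big\|_Q\le C_A .$$

*Proof.* Since $\delta j=Y\delta J+(\delta Y)\tilde J$, we must bound $(\delta Y)\tilde J^\parallel$.

Let $Q=Q(a_0,r)$ and $w=|b_0(a_0)|$. We have $X(Q)\subset Q(X(a_0),2r)$ and $|b(t,X(a_0))|\le2w$. So (12) gives
$$\langle J\rangle_{2,Q}+r^{-1}\sup_{Q\times Q}|\delta X_s|\le C_A(1+w/r)^{3/8}.$$
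If $w\le2(1+\|\nabla b_0\|_\infty)r$, the claim follows from $|\delta Y|\le C$.

Otherwise $w\ge r$ and $|b_0|\ge w/2$ on $Q$. By (5),
$$(\delta Y)\tilde b_0=\delta X_s-Y\delta b_0 ,$$
which is bounded by $C_Ar(w/r)^{3/8}$. Since $\tilde J^\parallel$ is parallel to $\tilde b_0$,
$$\|(\delta Y)\tilde J^\parallel\|_Q\le C_A(r/w)^{5/8}\langle J\rangle_{2,Q}\le C_A(r/w)^{1/4}\le C_A .\qquad∎$$

## 5. Time averages of the current

Let $K\subset[0,\tau]$ be an interval of length $h\le s_0$. A *weight on $K$* is a Lipschitz function $\psi$ that vanishes at the endpoints of $K$ and satisfies $|\dot\psi|\le1/h$. In particular $|\psi|\le1$. Write
$$\bar f(s,a)=\int_K\psi(t)f(t,s,a)\,dt,\qquad
\theta=\begin{cases}0&\text{if }\int_K\psi=0,\\ \varepsilon&\text{otherwise.}\end{cases}$$
In this section $\mu=\mu(K)$ and $s\in[0,h]$. The letter $E$ denotes any quantity of the form
$$E=C\theta+C_A\mu .$$

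Fix $t_1\in K$. We record three elementary estimates.

First, if a linear map $Z(t,s)$ satisfies $|Z_t|\le Cg$, then
$$|\overline{Zf}-Z(t_1,s)\bar f|\le C\mu\int_K|f|\,dt .\tag{13}$$

Second, if in addition $|Z-\mathrm{Id}|\le C\varepsilon$, then
$$\Big|\frac1h\int_0^h\overline{Z_s}\,ds\Big|=\frac1h\Big|\int_K\psi(t)\big(Z(t,h)-Z(t,0)\big)dt\Big|\le E .\tag{14}$$
Indeed, the bound $C\varepsilon$ always holds. When $\int\psi=0$, subtracting the values of $Z$ at time $t_1$ gives the bound $C\mu$.

Third, (7) gives $\partial_s\bar J=-\int_K\dot\psi\,W\,dt$. Hence
$$|\bar J(s,a)-\bar J(s',a)|\le C\mu\qquad(s,s'\in[0,h]).\tag{15}$$

**Lemma 7.** *For all $s\in[0,h]$ and all $a$, we have $|\bar J^\perp(s,a)|\le E$.*

*Proof.* Fix $a$ with $\rho=|b_0(a)|>0$. Then $|b(t,X)|\le2\rho$ for all $t$ and $s$. Evaluate the field $v$ of Lemma 5 at $(t,X(t,s,a))$. As a function of $(t,s)$ it satisfies
$$|v|\le C_A\rho,\qquad |v_s|\le4\rho g,\qquad |X_{ss}-v_t|\le C_A\rho g .$$
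Put $P(s)=-\int_K\dot\psi\,v\,dt$. Then
$$|P(s)-P(s')|\le4\rho\mu,\qquad |P-\overline{X_{ss}}|\le C_A\rho\mu .$$
Since $X_{ss}=Y_sb_0$, (14) with $Z=Y$ bounds the $s$-average of $\overline{X_{ss}}$ by $\rho E$. Therefore $|P(s)|\le\rho E$ for every $s$.

Next, integration by parts gives
$$\overline{Y^Tv_t}=Y(t_1,s)^TP-\int_K\dot\psi\,\big(Y-Y(t_1,s)\big)^Tv\,dt-\int_K\psi\,Y_t^Tv\,dt .$$
Both integrals are bounded by $C_A\rho\mu$. Hence $|\overline{Y^TX_{ss}}|\le\rho E$.

By (6),
$$J\times b_0=2Y^TX_{ss}-(Y^TY)_s\,b_0 .$$
Using (14) with $Z=Y^TY$, we find that the $s$-average of $\bar J\times b_0$ is bounded by $\rho E$. By (15), a bound of the same form holds for each $s$. Finally, $|\bar J\times b_0|=\rho|\bar J^\perp|$. ∎

**Lemma 8.** *If $\varepsilon$ is below an absolute constant and $\int_Kn\,dt\le1$, then $\|\bar J(0,\cdot)\|_*\le E$.*

*Proof.* Let $\beta=\sup_{0\le s\le h}\|\bar B(s,\cdot)\|_*$. This is finite because the solution is smooth. By (8), uniformly in $s$ and $Q$,
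$$\int_K\Big(\|\delta B\|_Q+\sup_a|J^\perp|\Big)dt\le C .$$
By Minkowski's inequality, each use of (13) below therefore costs at most $C\mu$.

*Step 1: comparing $J$ and $j$.* Lemma 6 says that
$$\delta J=Y^{-1}\delta j-Y^{-1}(\delta Y)\tilde J^\perp$$
up to an error bounded by $C_A$ in $\|\cdot\|_Q$. Integrate against $\psi$ and freeze the coefficients using (13). Then apply (4), Lemma 7 and $h\le\mu$. This gives
$$\|\delta\bar J-\delta\bar j\|_Q\le C\varepsilon\beta+E .\tag{16}$$

*Step 2: averaging along field lines.* The two-point matrix $Z=\tilde Y^{-1}Y$ satisfies the hypotheses of (14). By (5),
$$Z_s=\tilde Y^{-1}(\delta B)\,Y .$$
Only the difference $\delta B$ appears here, so the size of $B$ itself plays no role. By (13) and (4),
$$\|\overline{Z_s}-\delta\bar B\|_Q\le C\varepsilon\beta+C\mu .$$
Apply (14) and take antisymmetric parts:
$$\Big\|\frac1h\int_0^h\delta\bar j\,ds\Big\|_Q\le C\varepsilon\beta+E .$$
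Combining this with (15) and (16), we obtain for every $s\in[0,h]$
$$\|\bar j(s,\cdot)\|_*+\|\bar J(s,\cdot)\|_*\le C\varepsilon\beta+E .\tag{17}$$

*Step 3: recovering the full gradient.* Fix $s$ and $Q$, and let $B_Q(t)$ be the mean of $B(t,s,\cdot)$ on $Q$. Set $V=\overline{X_s-B_QX}$. By (5), (13) and (4),
$$\nabla_aV=\overline{(B-B_Q)Y}=\bar B-(\bar B)_Q+\mathcal R,\qquad \langle\mathcal R\rangle_{2,Q}\le C\varepsilon\beta+C\mu .$$
The trace of $\bar B$ vanishes, and its antisymmetric part is determined by $\bar j$. So (17) gives
$$\langle\operatorname{div}V\rangle_{2,Q}+\langle\operatorname{curl}V\rangle_{2,Q}\le C\varepsilon\beta+E .$$

Write $V=V_1+V_2$, with $V_1\in H_0^1(Q)$ and $V_2$ harmonic. Testing $\Delta V_1=\nabla\operatorname{div}V-\operatorname{curl}\operatorname{curl}V$ against $V_1$ yields
$$\langle\nabla V_1\rangle_{2,Q}\le C\varepsilon\beta+E .$$
For $0<\lambda\le1/2$, the interior estimate for harmonic functions gives
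$$\|\delta\nabla V_2\|_{\lambda Q}\le C\lambda\langle\nabla V_2\rangle_{2,Q}\le C\lambda(\beta+E).$$
Therefore
$$\|\delta\bar B\|_{\lambda Q}\le C\lambda\beta+C\lambda^{-d/2}(\varepsilon\beta+E).$$

Take the supremum over $Q$ and $s$, so that the left side becomes $\beta$. Choose $\lambda$ with $C\lambda\le1/4$, and then require $C\lambda^{-d/2}\varepsilon\le1/4$. We get $\beta\le E$, and (17) completes the proof. ∎

Define the seminorm
$$N(f)=\|f\|_*+\sup|f^\perp| .$$
It satisfies $N(f)\le C\sup|f|$. Lemma 6 and (F3) give
$$n(t)\le C\,N\big(J(t,0,\cdot)\big)+C_A .\tag{18}$$
By Lemmas 7 and 8, whenever $|K|\le s_0$ and $\int_Kn\le1$, every weight $\psi$ on $K$ satisfies
$$N\Big(\int_K\psi(t)J(t,0,\cdot)\,dt\Big)\le C\theta+C_A\mu(K).\tag{19}$$

## 6. Removing the time average

Let $\varphi_K$ be the symmetric tent function on $K$ with integral 1, extended by zero. Then $\varphi_K\le2/|K|$ and $|\dot\varphi_K|\le4/|K|^2$. Put
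$$J_K=\int_K\varphi_K(t)J(t,0,\cdot)\,dt .$$
Call $K$ *short* if $|K|\le s_0$ and $|K|\sup_{t\in K}\|\nabla b(t)\|_\infty\le1$.

**Lemma 9.** *If $K$ is short, then*
$$\int_K\sup_a|J(t,0,a)-J_K(a)|\,dt\le C\mu(K).$$

*Proof.* Let $h=|K|$ and $\mu=\mu(K)$, and fix $a$. By (7), for times in $K$,
$$|(\partial_t-\partial_s)(J+W)|\le Cg/h .$$
For $t,t'\in K$, integrate along the characteristic from $(t,0)$ to $(t',t-t')$. Since $|W|\le Cg$,
$$|J(t,0)-J(t',t-t')|\le C\big(g(t)+g(t')+\mu/h\big).$$
Since $J_s=W_t$, we also have
$$J(t',t-t')-J(t',0)=\frac d{dt'}\int_0^{t-t'}W(t',s)\,ds+W(t',t-t').$$
Multiply both relations by $\varphi_K(t')$ and integrate in $t'$, integrating by parts in the second. The result is
$$|J(t,0)-J_K|\le C\big(g(t)+\mu/h\big),$$
uniformly in $a$. Now integrate over $t\in K$. ∎

**Lemma 10.** *Let $I\subset[0,\tau]$ be an interval with $|I|\le s_0$ and $\int_In\,dt\le1$. If $I$ is a union of $2^q$ consecutive short intervals, of arbitrary lengths, then*
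$$\int_In\,dt\le C\varepsilon+C_A(q+1)\mu(I).$$

*Proof.* We first show that for all intervals $K'\subset K\subset I$,
$$|K'|\,N(J_{K'}-J_K)\le C_A\mu(K).\tag{20}$$
Choose intervals $K'=K_0\subset\dots\subset K_m=K$ with $|K_i|=2^i|K'|$ for $i<m$ and $|K_m|\le2|K_{m-1}|$. The function
$$\tfrac1{20}|K_{i+1}|\,(\varphi_{K_i}-\varphi_{K_{i+1}})$$
is a weight on $K_{i+1}$ with integral zero. So (19) applies with $\theta=0$ and gives
$$N(J_{K_i}-J_{K_{i+1}})\le C_A2^{-i}\mu(K)/|K'| .$$
Summing over $i$ proves (20).

Now make the $2^q$ short intervals the leaves of a binary tree of depth $q$ with root $I$, by repeatedly merging adjacent pairs. If $K$ has children $K^-$ and $K^+$, then (20) gives
$$|K^-|N(J_{K^-})+|K^+|N(J_{K^+})\le|K|N(J_K)+C_A\mu(K).$$
At the root, (19) with $\psi=\frac14|I|\varphi_I$ gives
$$|I|N(J_I)\le C\varepsilon+C_A\mu(I).$$
Each generation of the tree partitions $I$. Hence
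$$\sum_{\text{leaves }K}|K|\,N(J_K)\le C\varepsilon+C_A(q+1)\mu(I).$$
Apply Lemma 9 on each leaf, and then (18). ∎

## 7. Proofs of the main results

### Proof of Proposition 3

Fix the absolute constant $\varepsilon$ so that all earlier requirements hold and the term $C\varepsilon$ in Lemma 10 is at most $1/2$. Set
$$L=\log(e+\|z\|_{H^\sigma}),\qquad M=1+\|\nabla u\|_\infty+\|\nabla b\|_\infty,\qquad \Gamma=1+\|\omega^+\|_\infty+\|\omega^-\|_\infty .$$
By (F2) and (F3),
$$M\le C_\sigma L\,(g+n),\qquad M\le C_\sigma L\,\Gamma,\qquad \Gamma\le CM .\tag{21}$$
By (F1), $\dot L\le C_\sigma M$. Therefore
$$\log L(t)\le C_A+C_\sigma\int_0^tn\,dt' .\tag{22}$$
It remains to bound $\int_0^\tau n$.

Starting from time 0, mark off consecutive intervals $I_1,\dots,I_m$ with $\int_{I_k}n=1$, until the remaining integral is less than 1. We claim that
$$\mu(I_k)\ge\frac1{C_Ak}.\tag{23}$$

If $|I_k|>s_0$, this is immediate because $s_0\ge1/C_A$. Otherwise let $\Lambda=\sup_{I_k}L\ge1$. By (22), $\log\Lambda\le C_Ak$. By (21), $\int_{I_k}M\le C_\sigma\Lambda$.

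The transport equations (9) give $|\dot\Gamma|\le CM^2$ almost everywhere. Hence, by (21),
$$\Big|\frac d{dt}\log\Gamma\Big|\le C_\sigma\Lambda M\quad\text{on }I_k .$$
Divide $I_k$ into $2^q\le C_\sigma\Lambda^2$ consecutive intervals $K$, each satisfying $\int_KM\le c_\sigma/\Lambda$. If $c_\sigma$ is small enough, then $\Gamma$ varies by a factor of at most 2 on each $K$, and
$$|K|\sup_KM\le C_\sigma\Lambda\int_K\Gamma\le C_\sigma\Lambda\int_KM\le1 .$$
So all these intervals are short, and $q+1\le C_Ak$. Lemma 10 now gives
$$1\le\tfrac12+C_Ak\,\mu(I_k),$$
which proves (23).

Summing (23), we obtain
$$\sum_{k=1}^m\frac1k\le C_A\,\mu([0,\tau])\le2C_A .$$
The harmonic series diverges, so $m$ is bounded in terms of $A$ and $\sigma$. Since $\int_0^\tau n\le m+1$, (22) proves the proposition for $d=3$.

For $d=2$, the relation $\det Y=1$ gives $Y^T(B-B^T)Y=B-B^T$, and likewise for $U$. So (7) holds for the scalars $W=\omega(t,X)$ and $J=j(t,X)$. Set $f^\perp=0$ for every $f$. Then (16) is trivial and (18) follows from (F3), so Lemmas 4–7 are not needed. Equation (9) holds without the term $j\cdot\nabla b$. The rest of the proof is unchanged. ∎

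### Proof of Theorem 1

First let $z$ be an $H^\sigma$ solution on $[0,\tau]$, with $\tau\le1$, $\|z(0)\|_{H^\sigma}\le A$ and $\int_0^\tau\|\nabla u\|_\infty\le\varepsilon/2$. Mollify the initial data, and let $z^k$ be the resulting $H^\infty$ solutions.

By Proposition 3 and (F1), $z^k$ exists and satisfies $\|z^k\|_{H^\sigma}\le C_A$ as long as $t\le\tau$ and $\int_0^t\|\nabla u^k\|_\infty\le\varepsilon$. On that time range, the $L^2$ energy estimate gives
$$\|z^k-z\|_2\le\|z^k(0)-z(0)\|_2\exp\Big(C\int_0^\tau\|\nabla z\|_\infty\Big).$$
By interpolation, $\|\nabla u^k-\nabla u\|_\infty\to0$ uniformly on that range. For large $k$ the range is therefore all of $[0,\tau]$. Passing to the limit gives $\|z\|_{H^\sigma}\le C_A$ on $[0,\tau]$.

In general, divide $[0,T)$ into at most $1+T+2\kappa/\varepsilon$ intervals, each of length at most 1 and each with $\int\|\nabla u\|_\infty\le\varepsilon/2$. Apply the preceding bound successively, using compact subintervals of the last one. This gives the stated estimate, and (F1) gives the continuation. ∎

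### Proof of Corollary 2

Let $z^0$ be the ideal solution with the same data as $z$. Consider the maximal initial subinterval of $[0,T]$ on which $z^0$ exists and
$$\|\nabla(z-z^0)\|_\infty\le1/T .$$
On this interval $\int\|\nabla u^0\|_\infty\le\kappa+1$. Theorem 1 gives $\|z^0\|_{H^\sigma}\le R_0$, with $R_0$ depending only on $A,T,\kappa,\sigma$. Hence $\|\nabla z\|_\infty\le C_\sigma R_0+1/T$, and (F1) gives $\|z\|_{H^\sigma}\le R$ with the same dependence.

The $L^2$ energy estimate for the difference is
$$\frac d{dt}\|z-z^0\|_2^2\le C\|\nabla z^0\|_\infty\|z-z^0\|_2^2+(\nu+\eta)\|\nabla z^0\|_2^2 .$$
Gronwall's inequality and interpolation give
$$\|\nabla(z-z^0)\|_\infty\le C_1(\nu+\eta)^\gamma,$$
where $\gamma>0$ and $C_1$ depend only on $A,T,\kappa,\sigma$. Choose $\nu_0$ so that $C_1\nu_0^\gamma\le1/(2T)$. By continuity, the maximal subinterval is all of $[0,T]$. ∎

## References

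1. J. T. Beale, T. Kato, A. Majda, Remarks on the breakdown of smooth solutions for the 3-D Euler equations, *Comm. Math. Phys.* 94 (1984).
2. R. Caflisch, I. Klapper, G. Steele, Remarks on singularities, dimension and energy dissipation for ideal hydrodynamics and MHD, *Comm. Math. Phys.* 184 (1997).
3. M. Cannone, Q. Chen, C. Miao, A losing estimate for the ideal MHD equations with application to blow-up criterion, *SIAM J. Math. Anal.* 38 (2007).
4. Q. Chen, C. Miao, Z. Zhang, The Beale–Kato–Majda criterion for the 3D magneto-hydrodynamics equations, *Comm. Math. Phys.* 275 (2007).
5. Q. Chen, C. Miao, Z. Zhang, On the regularity criterion of weak solution for the 3D viscous magneto-hydrodynamics equations, *Comm. Math. Phys.* 284 (2008); arXiv:0711.0123.
6. D. Cobb, F. Fanelli, Symmetry breaking in ideal magnetohydrodynamics: the role of the velocity, arXiv:2102.13586 (2021).
7. J. Fan, T. Ozawa, Regularity criteria for the magnetohydrodynamic equations with partial viscous terms and the Leray-α-MHD model, *Kinet. Relat. Models* 2 (2009).
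8. M. Giardi, Ideal MHD below the classical well-posedness threshold, arXiv:2609.01093 (2026).
9. C. He, Z. Xin, On the regularity of weak solutions to the magnetohydrodynamic equations, *J. Differential Equations* 213 (2005).
10. T. Kato, G. Ponce, Commutator estimates and the Euler and Navier–Stokes equations, *Comm. Pure Appl. Math.* 41 (1988).
11. H. Kozono, Y. Taniuchi, Limiting case of the Sobolev inequality in BMO, with application to the Euler equations, *Comm. Math. Phys.* 214 (2000).
12. Z. Lei, Y. Zhou, BKM's criterion and global weak solutions for magnetohydrodynamics with zero viscosity, arXiv:0901.2683 (2009).
13. C. Miao, B. Yuan, Well-posedness of the ideal MHD system in critical Besov spaces, *Methods Appl. Anal.* 13 (2006).
14. W. A. Newcomb, Lagrangian and Hamiltonian methods in magnetohydrodynamics, *Nuclear Fusion Suppl.*, Part 2 (1962).
15. P. G. Schmidt, On a magnetohydrodynamic problem of Euler type, *J. Differential Equations* 74 (1988).
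16. Y. Zhou, Remarks on regularities for the 3D MHD equations, *Discrete Contin. Dyn. Syst.* 12 (2005).
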